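\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}
\title{Coulomb gases with rough holes:\\ the entropy of the balayage measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the probability that a planar Coulomb gas of $n$ particles, at any inverse temperature $\beta>0$, leaves an open set $\Omega$ empty. We require no smoothness, rectifiability or connectivity of $\Omega$, only some thickness of its complement. We determine this probability up to a factor $e^{O(n)}$. The correction to the $n^2$ term is the entropy of the balayage measure, taken at the scale where that measure carries one particle. We evaluate this entropy in terms of the level sets of the torsion function. The coefficient of $n\log n$ turns out to be universal among finitely connected holes, fractal or not, while infinitely connected holes can change it. We also obtain, up to $O(n)$, the free energy of gases living on fractals and the Fekete energy of every uniformly perfect compact set.
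\end{abstract}
\noindent{\small{\sc AMS Subject Classification (2020)}: 31A15, 60F10, 82B21, 30C85}

\noindent{\small{\sc Keywords}: Coulomb gas, hole probability, balayage measure, harmonic measure, Fekete points.}

\section{Introduction}

A planar Coulomb gas is a random configuration of $n$ points with law proportional to
\begin{align}\label{gas}
\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^n e^{-n\frac\beta2Q(z_j)}\,d^2z_j .
\end{align}
For large $n$ the points fill the support $S$ of an equilibrium measure $\mu_0$. If they are excluded from an open set $\Omega\subset S$, the displaced charge settles on $\partial\Omega$ according to the balayage measure $\nu=\mathrm{Bal}(\mu_0|_\Omega,\partial\Omega)$.

Let $\cP_n$ be the probability that no point lies in $\Omega$. Adhikari and Reddy \cite{AR}, Adhikari \cite{A} and Charlier \cite{C23} proved that $\log\cP_n=-Cn^2+o(n^2)$, with $C$ given in terms of $\nu$, under hypotheses such as an exterior ball condition. As far as we know, further terms have been published only in rotation-invariant situations; see \cite{F,C21,AFLS,N} for $\beta=2$. The free energy expansions of \cite{LS,AS} hold for every $\beta$, but they concern equilibrium measures with a bounded density. They therefore exclude $\nu$.

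Let $B_r(z)$ be the open disk with center $z$ and radius $r$. Charlier and Lenells \cite{CL} showed how the small-scale behavior of $\nu$ responds to a corner of opening $\pi\alpha$ at $z_0$. If $\mu_0$ has a positive density there, then $\nu(B_r(z_0))$ is of order $r^{\min\{2,1/\alpha\}}$, with an extra logarithm when $\alpha=\frac12$. Their motivation was that this rate should govern the gas near $z_0$; for analytic walls and $\beta=2$, see \cite{CW}. On a general wall the rate varies from point to point and from scale to scale. This leads to the following question.

\begin{enumerate}
\item[] \textbf{Question:} Suppose that
\begin{itemize}
\item $\beta>0$ is arbitrary, and
\item $\partial\Omega$ may be fractal and may have infinitely many components.
\end{itemize}
How does the behavior of $\nu(B_r(z))$ as $r\to0$ enter the asymptotics of $\cP_n$?
\end{enumerate}

Let $r_n(z)$ be the radius at which $B_r(z)$ carries one particle of $n\nu$, capped at the bulk spacing $n^{-1/2}$. Under two thickness conditions on $\C\setminus\Omega$, we prove that
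\begin{align}\label{answer}
\log\cP_n=-Cn^2+\Big(\frac\beta2-2\Big)n\int\log\frac{1}{\sqrt n\,r_n(z)}\,d\nu(z)+O(n).
\end{align}
We also evaluate the integral, with the following consequences.
\begin{enumerate}
\item For finitely connected holes, the second term is $(\frac\beta4-1)\mu_0(\Omega)\,n\log n$ to leading order, whatever the boundary looks like. For a quasidisk, such as the von Koch snowflake, this holds with error $O(n)$.

\item For infinitely connected holes there is an additional explicit term, which counts the islands in the level sets of the torsion function. It is $O(n)$ exactly under a condition of Parreau--Widom type (for $\beta\ne4$). It can be of order $n\log n$, so that universality fails.

\item Analogous formulas hold for gases confined to a compact set, including zero temperature. In particular, the maximal discriminant of $n$ points on any continuum of capacity one is at most $(Cn)^n$ with an absolute constant $C$. This removes the logarithm from Pommerenke's bound $(Cn\log n)^n$ \cite{P64}.
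\end{enumerate}

The proofs use several known ideas. These are the splitting of the energy and Onsager's smearing of charges, as in \cite{SS,RS}, and trial configurations drawn from a partition into pieces of equal mass, as in \cite{RSZ}. We also use the relation between the entropy of harmonic measure and the critical points of the Green function, due to Carleson \cite{Car} and to Jones and Wolff \cite{JW}. The new point is that $\log r_n$ has Dirichlet integral $O(n)$, although it may oscillate by as much as $\log n$ along the wall. As a result, the gas can gain no more than $O(n)$ by moving particles toward favorable parts of the wall.

\section{Main results}

Throughout, $C$ and $c$ are positive constants, independent of $n$, whose values may change. We write $|E|$ for the area of a set $E$. A closed set $K\subset\C$ satisfies the \emph{capacity density condition} if, for some $c_0>0$,
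\begin{align}\label{A}\tag{A}
\capa\big(K\cap\overline{B_r(x)}\big)\ge c_0r\qquad\text{for all }x\in K,\ 0<r\le1 .
\end{align}
This is equivalent to $K$ being uniformly perfect \cite{P79}. It holds if the diameters of the components of $K$ are bounded below. It also holds if $|K\cap B_r(x)|\ge cr^2$ for all such $x$ and $r$.

\subsection{Holes of arbitrary shape}\label{sec:holes}

Let $Q\in C^3(\C)$ satisfy $Q(z)\ge(2+\epsilon)\log|z|$ for some $\epsilon>0$ and all large $|z|$. Its equilibrium measure is $d\mu_0=\frac1{4\pi}\Delta Q\,1_S\,d^2z$ with $S$ compact \cite{SaTo,HM}. Let $\Omega\subset S$ be open, with $\Delta Q>0$ on $\bar\Omega$, and put $K=\C\setminus\Omega$.

Under \eqref{A}, every point of $\partial\Omega$ is regular for the Dirichlet problem. Hence there is a unique continuous function $u$ on $\C$, the \emph{torsion function}, such that
\[
-\Delta u=\Delta Q\quad\text{in }\Omega,\qquad u=0\quad\text{on }K .
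\]
The balayage measure is $\nu=\int_\Omega\omega(z,\cdot,\Omega)\,d\mu_0(z)$, where $\omega$ is harmonic measure. We define
\begin{align}\label{rn}
r_n(z)=\sup\Big\{r\le n^{-1/2}:\nu(B_r(z))\le\frac1n\Big\},\qquad
H_n=\int\log\frac1{\sqrt n\,r_n}\,d\nu .
\end{align}
The lower bound on $\cP_n$ requires that the particles have some room near the wall:
\begin{align}\label{B}\tag{B}
\int\log\frac1{\theta}\,d\nu<\infty,\qquad\text{where}\quad\theta(x)=\inf_{0<r\le1}\frac{|K\cap B_r(x)|}{\pi r^2}.
\end{align}

\begin{theorem}[Hole probability]\label{th1}
Let $\beta>0$ and assume \eqref{A} and \eqref{B}. Then, as $n\to\infty$,
\begin{align}\label{main}
\log\cP_n=-\frac\beta4\,n^2\int u\,d\mu_0+\Big(\frac\beta2-2\Big)nH_n+O(n).
\end{align}
The upper bound contained in \eqref{main} holds under \eqref{A} alone.
\end{theorem}

To evaluate $H_n$, let $N(s)$ be the number of bounded components of $\{u\le s\}$. Write $d(z)=\dist(z,K)$ and put
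\[
W_n=\frac12\int_{1/n}^\infty N(s)\,ds,\qquad L_n=\int_\Omega\log\big(2+\min\{n,1/d(z)\}\big)\,d^2z .
\]
By dominated convergence, $L_n=o(\log n)$ for every $\Omega$. Moreover, $L_n$ is bounded if
\begin{align}\label{Cc}\tag{C}
\int_\Omega|\log d(z)|\,d^2z<\infty,
\end{align}
which is the case whenever $\partial\Omega$ has upper Minkowski dimension less than $2$.

\begin{theorem}[Entropy of the balayage measure]\label{th2}
Under \eqref{A},
\[
H_n=\tfrac12\mu_0(\Omega)\log n+W_n+O(L_n).
\]
\end{theorem}

Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec:th1} and \ref{sec:th2}. To state what they imply together, define $R_n$ by
\begin{align}\label{univ}
\log\cP_n=-\frac\beta4\,n^2\int u\,d\mu_0+\Big(\frac\beta4-1\Big)\mu_0(\Omega)\,n\log n+R_n .
\end{align}
Under \eqref{A} and \eqref{B}, we then have $R_n=(\frac\beta2-2)nW_n+O(nL_n)$.

\begin{corollary}[Universality and its failure]\label{cor}
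Assume \eqref{A} and \eqref{B}.
\begin{enumerate}[$(i)$]
\item If $K$ has finitely many bounded components, then $R_n=o(n\log n)$. If \eqref{Cc} also holds, then $R_n=O(n)$.
\item If $\beta\ne4$ and \eqref{Cc} holds, then $R_n=O(n)$ if and only if $\int_0^\infty N(s)\,ds<\infty$.
\item Every open disk contained in $S$, on whose closure $\Delta Q>0$, contains a hole satisfying \eqref{A} and \eqref{B} with $W_n\ge c\log n$ for large $n$. For this hole, $\liminf|R_n|/(n\log n)>0$ whenever $\beta\neq4$.
\end{enumerate}
\end{corollary}

\begin{remark}
Quasidisks satisfy \eqref{A}, \eqref{B} and \eqref{Cc}. For $Q=|z|^2$, $\beta=2$ and $\Omega=B_r(0)$, formula \eqref{univ} reduces to $-\frac{r^4}4n^2-\frac{r^2}2n\log n+O(n)$, in agreement with \cite{F}. The condition in $(ii)$ is Widom's condition \cite{W}, with $u$ in place of the Green function.
\end{remark}

\begin{remark}
Suppose that the local dimension $D(z)=\lim_{r\to0}\log\nu(B_r(z))/\log r$ exists for $\nu$-almost every $z$. Then \eqref{rnlower} below and dominated convergence give
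\[
\frac{H_n}{\log n}\to\int\Big(\frac1{\min\{D,2\}}-\frac12\Big)d\nu .
\]
So the coefficient of $n\log n$ measures the dimension of harmonic measure. Its universality in $(i)$ reflects Makarov's theorem that this dimension is $1$ for simply connected domains \cite{M}. The inequality $W_n\ge0$ reflects the theorem of Jones and Wolff that it never exceeds $1$ \cite{JW}. We use neither theorem.
\end{remark}

\begin{remark}
Condition \eqref{B} cannot simply be dropped. Removing a radial slit from a disk preserves \eqref{A} and leaves $\cP_n$ unchanged, but it decreases $\int u\,d\mu_0$. We do not identify the term of order $n$ in \eqref{main}.
\end{remark}

\subsection{Gases on compact sets}\label{sec:compact}

Now let $K$ be a compact set of capacity one, and let $G$ be the Green function of the unbounded component of $\C\setminus K$ with pole at infinity. Put
\[
W_n(K)=\sum_{\nabla G(w)=0}\Big(G(w)-\frac1n\Big)_+,\qquad V_n(K)=\max_{z_1,\dots,z_n\in K}\prod_{j\ne k}|z_j-z_k|,
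\]
where the critical points $w$ are counted with multiplicity. A measure $\tau$ with support $K$ is \emph{$\delta$-regular}, with $0<\delta\le2$, if $cr^\delta\le\tau(B_r(x))\le Cr^\delta$ for $x\in K$ and $0<r\le1$.

\begin{theorem}[Compact sets]\label{th3}
Let $K$ be a compact set of capacity one that satisfies \eqref{A}. Then
\begin{align}\label{fekete}
\log V_n(K)=n\log n+nW_n(K)+O(n),
\end{align}
where the implied constant depends only on $c_0$ and $\diam K$. If $K$ supports a $\delta$-regular measure $\tau$, then for every $\beta>0$,
\begin{align}\label{fractal}
\log\int_{K^n}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^nd\tau(z_j)=n\log n+\Big(\frac\beta2-\delta\Big)n\big(\log n+W_n(K)\big)+O(n).
\end{align}
\end{theorem}

The proof is given in Section \ref{sec:th2}, and applications follow in Section \ref{sec:app}. For $\beta=2$ and area measure on a quasidisk, \eqref{fractal} also follows from the Grunsky determinant formula of Johansson and Viklund \cite{JV}.

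\section{Local structure of $\nu$}\label{sec:local}

We treat the two situations together. \emph{Case (H)} is the setting of Section \ref{sec:holes}; here we also allow $\Omega=\emptyset$. \emph{Case (K)} is the setting of Section \ref{sec:compact}. In that case we put $Q=0$, let $\Omega$ be the unbounded component of $\C\setminus K$, and let $\nu$ be the equilibrium measure of $K$. We set $u=2G$, extended by zero, and define $r_n$ and $H_n$ by \eqref{rn}.

We assume \eqref{A} from now on. In both cases $u\ge0$ is continuous, vanishes on $K$, is $C^3$ in $\Omega$, and satisfies
\begin{align}\label{lap}
\Delta u=4\pi\nu-q,\qquad q:=1_\Omega\Delta Q,\qquad0\le q\le\Lambda,
\end{align}
for some constant $\Lambda$. We always take $n$ large. In case (K), every constant depends only on $c_0$ and $\diam K$, and on $\beta$ and $\tau$ where these occur.

\begin{lemma}\label{decay}
There is a $\kappa\in(0,1]$ such that, for $0<s\le r\le1$,
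\begin{align}
\nu(B_s(z))&\le C(s/r)^\kappa\big(\nu(B_r(z))+r^2\big)&&\text{if }z\in\C,\label{decaynu}\\
\sup_{B_s(x)}u&\le C(s/r)^\kappa\big(\nu(B_r(x))+r^2\big)&&\text{if }x\in K\text{ and }s\le r/2.\label{decayu}
\end{align}
\end{lemma}
\begin{proof}
Fix $x\in K$, and put
\[
M(r)=\sup_{B_r(x)}u,\qquad J(r)=r^2+\int_0^r\nu(B_s(x))\frac{ds}s .
\]
By \eqref{A}, Brownian motion started in $B_{r/4}(x)$ hits $K$ before leaving $B_r(x)$ with probability at least some $c>0$; see \cite[Chapter III]{GM}. The function $\big(u-\frac\Lambda4(r^2-|z-x|^2)\big)_+$ is subharmonic in $B_r(x)$ and vanishes on $K$. Therefore $M(r/4)\le(1-c)M(r)+\Lambda r^2/4$. Iteration gives, for some $\kappa\in(0,1]$,
\begin{align}\label{Mdecay}
M(s)\le C(s/r)^\kappa\big(M(r)+r^2\big).
\end{align}

Since $u(x)=0$, Jensen's formula and \eqref{lap} show that the mean of $u$ over $\partial B_r(x)$ is $2J(r)+O(r^2)$. The function $u+\frac\Lambda4|z-x|^2$ is non-negative and subharmonic. It follows that
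\[
J(r)\le C(M(r)+r^2),\qquad M(r/2)\le CJ(r).
\]
With \eqref{Mdecay}, this gives $J(s)\le C(s/r)^\kappa J(r)$. Choose a fixed $\eta$ so that $J(\eta r)\le J(r)/2$. Since $J(r)\le J(\eta r)+r^2+\nu(B_r(x))\log\frac1\eta$, we obtain
\[
J(r)\le C\big(\nu(B_r(x))+r^2\big).
\]
This proves \eqref{decayu}. It also proves \eqref{decaynu} for $z\in K$, because $\nu(B_s(x))\le J(2s)/\log2$.

For general $z$ we may assume that $s\le r/4$ and that $B_s(z)$ contains a point $x\in K$. Then $B_s(z)\subset B_{2s}(x)$ and $B_{r/2}(x)\subset B_r(z)$, so the previous case applies.
\end{proof}

By its definition, $r_n$ is $1$-Lipschitz, and it equals $n^{-1/2}$ at distance greater than $n^{-1/2}$ from $\supp\nu$. Taking $r=1$ in \eqref{decaynu}, we get
\begin{align}\label{rnlower}
cn^{-1/\kappa}\le r_n\le n^{-1/2}.
\end{align}

Fix a half-open square $\cS$ that contains the $2$-neighborhood of $S$ in case (H), and of $K$ in case (K). Subdivide it dyadically, and write $\ell_P$ for the side length of a square $P$. A \emph{cell} is a maximal dyadic square $P$ with $20\ell_P\le\inf_Pr_n$. The cells partition $\cS$.

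Let $B_P$ be the disk of radius $2\ell_P$ concentric with the cell $P$. It contains $B_{\ell_P}(x)$ for every $x\in P$. By maximality and the Lipschitz property,
\begin{align}\label{comparable}
10\ell_P\le r_n\le60\ell_P\qquad\text{on }2B_P .
\end{align}
In particular, the disks $2B_P$ have bounded overlap. Let $\mathcal T$ be the tree consisting of the cells and all their dyadic ancestors.

\begin{lemma}\label{count}
The tree $\mathcal T$ has $O(n)$ elements. Consequently,
\begin{align}\label{dirichlet}
\int_\cS\frac{d^2z}{r_n^2}\le Cn,\qquad\int_\C|\nabla\log r_n|^2d^2z\le Cn,\qquad\int_\C\log\frac1{\sqrt n\,r_n}\,d^2z\le C .
\end{align}
\end{lemma}
\begin{proof}
Put $t=41^{-2}/n$. Let $\mathcal A$ be the family of dyadic squares with $\ell_P\le n^{-1/2}/20$ and $\nu(P)\ge t$. It is finite by \eqref{decaynu}. We claim that
\[
\Sigma:=\sum_{P\in\mathcal A}\big(\nu(P)/t\big)^{1/2}\le Cn .
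\]
Since $\nu$ need not be doubling, we first discard some squares. Call $P$ \emph{good} if $\nu(5P)\le250^2\nu(P)$. If $P\in\mathcal A$ is not good, then one of the $25$ squares $P'$ that make up $5P$ has $\nu(P')\ge50^2\nu(P)$, and $P'\in\mathcal A$. So the squares that are not good contribute at most $\frac{25}{50}\Sigma$.

For $x\in P$ we have $P\subset B_{2\ell_P}(x)\subset5P$. Summing over the good squares, we obtain
\[
\Sigma\le\frac Ct\int\sum_{P\in\mathcal A,\ P\ni x}\Big(\frac{\nu(B_{2\ell_P}(x))}t\Big)^{-1/2}d\nu(x).
\]
Fix $x$, and let $\ell_0$ be the side of the smallest square of $\mathcal A$ that contains $x$. For each $P$ in the inner sum, \eqref{decaynu} gives
\[
t\le\nu(B_{2\ell_0}(x))\le C(\ell_0/\ell_P)^\kappa\big(\nu(B_{2\ell_P}(x))+\tfrac1n\big)\le C(\ell_0/\ell_P)^\kappa\,\nu(B_{2\ell_P}(x)).
\]
The inner sum is thus dominated by a geometric series, and the claim follows. In particular $\#\mathcal A\le Cn$.

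There are $O(n)$ dyadic squares with $\ell_P>n^{-1/2}/20$. Any other $P\in\mathcal T$ that is not a cell contains a point $z$ with $r_n(z)<20\ell_P$, so that $\nu(B_{20\ell_P}(z))>1/n$. Hence $41P$ contains a square of $\mathcal A$ of the same size as $P$, and there are $O(n)$ such $P$. Each cell is a child of a square that we have counted, so $\#\mathcal T\le Cn$.

The first bound in \eqref{dirichlet} now follows from \eqref{comparable}. It implies the other two, because their integrands vanish outside $\cS$ and are at most $r_n^{-2}$ and $(nr_n^2)^{-1}$, respectively.
\end{proof}

\section{Estimates of the energy}\label{sec:energy}

For a compactly supported signed measure $\sigma$, write
\[
U^\sigma(z)=\int\log\frac1{|z-w|}\,d\sigma(w),\qquad I(\sigma)=\int U^\sigma d\sigma,\qquad I_Q(\sigma)=I(\sigma)+\int Q\,d\sigma .
\]
If $\sigma$ has finite energy and total mass zero, then
\begin{align}\label{dual}
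I(\sigma)=\sup_f\frac{2\pi\,(\int f\,d\sigma)^2}{\int|\nabla f|^2d^2z},
\end{align}
where $f$ ranges over the non-constant Lipschitz functions that are constant outside a compact set.

In case (K), put $\mu=\nu$ and $\zeta=0$. In case (H), put $\mu=\mu_0|_K+\nu$ and $\zeta=2U^{\mu_0}+Q-F$, where $F$ is the constant for which $\zeta\ge0$ on $\C$ and $\zeta=0$ on $S$. Since $\Delta\zeta$ is locally bounded, Harnack's inequality gives
\begin{align}\label{zeta}
\zeta(z)\le C\dist(z,S)^2\qquad\text{when }\dist(z,S)\le1 .
\end{align}
Moreover $U^\mu=U^{\mu_0}-u/2$. Hence $\zeta=2U^\mu+Q-F$ on $K$, and
\begin{align}\label{leading}
I_Q(\mu)-I_Q(\mu_0)=I(\mu-\mu_0)=\frac12\int u\,d\mu_0 .
\end{align}

In both cases, the energy $\cE=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+n\sum_jQ(z_j)$ of a configuration in $K^n$ splits as
\begin{align}\label{split}
\cE=n^2I_Q(\mu)+n\sum_j\zeta(z_j)+F_n,
\end{align}
where
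\[
F_n=\sum_{j\ne k}\log\frac1{|z_j-z_k|}-2n\sum_jU^\mu(z_j)+n^2I(\mu).
\]
By \eqref{decaynu} with $r=r_n(z)$, and because $\mu-\nu$ has a bounded density,
\begin{align}\label{frostman}
n\mu(B_s(z))\le C\big(s/r_n(z)\big)^\kappa,\qquad z\in\C,\ 0<s\le r_n(z).
\end{align}
In particular, $n\mu(P)\le C$ for every cell $P$.

The next lemma bounds $F_n$ from below. It contains a free parameter $\gamma$, which lets us trade the values of $\log r_n$ at the particles for its average.

\begin{lemma}\label{onsager}
For every $\gamma\in\R$ there is a constant $C_\gamma$ such that every configuration satisfies
\[
F_n\ge(1+\gamma)\sum_j\log r_n(z_j)-\gamma n\int\log r_n\,d\mu-C_\gamma n .
\]
\end{lemma}
\begin{proof}
Let $\lambda_j$ be the uniform probability measure on the circle with center $z_j$ and radius $\rho_j=r_n(z_j)/2$. Put $\sigma=\sum_j\lambda_j-n\mu$. We have $I(\lambda_j)=-\log\rho_j$, and superharmonicity gives $\int U^{\lambda_j}d\lambda_k\le-\log|z_j-z_k|$ for $j\ne k$. By \eqref{frostman},
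\[
U^\mu(z_j)-\int U^\mu d\lambda_j=\int_0^{\rho_j}\mu(B_s(z_j))\frac{ds}s\le\frac Cn .
\]
Therefore
\[
I(\sigma)\le F_n-\sum_j\log r_n(z_j)+Cn .
\]
On the other hand, \eqref{dual} and \eqref{dirichlet} give
\[
\gamma\int\log r_n\,d\sigma\le I(\sigma)+\frac{\gamma^2}{8\pi}\int|\nabla\log r_n|^2d^2z\le I(\sigma)+C\gamma^2n .
\]
Finally, $|\log r_n-\log r_n(z_j)|\le\log2$ on $\supp\lambda_j$. Combining these three estimates proves the lemma.
\end{proof}

We next construct random configurations whose energy matches the case $\gamma=-1$ of this bound. From here on, sums over $P$ run over the cells with $\mu(P)>0$.

\begin{lemma}\label{trial}
For each such cell, let $\lambda_P$ be a probability measure on $K\cap B_P$ with
\[
e_P:=\iint\log\frac{4\ell_P}{|x-y|}\,d\lambda_P(x)\,d\lambda_P(y)<\infty .
\]
Put $\sigma=\sum_P\mu(P)\lambda_P$. There are probability measures $\sigma_1,\dots,\sigma_n$ with sum $n\sigma$ such that, if the points $z_j$ are independent with laws $\sigma_j$, then
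\[
\mathbb EF_n\le n\int\log r_n\,d\mu+Cn\Big(1+\sum_P\mu(P)e_P\Big).
\]
\end{lemma}
\begin{proof}
Place the measure $n\mu(P)\lambda_P$ at the leaf $P$ of $\mathcal T$, and work toward the root. At each square, add up the measures that have arrived there. Split off as many measures of mass one as possible, and pass the remainder, which has mass less than one, to the parent. The total mass is the integer $n$, so nothing remains at the root.

This produces $\sigma_1,\dots,\sigma_n$. If $\sigma_j$ is split off at a square of side $\ell_j$, its support has diameter at most $6\ell_j$. Hence $I(\sigma_j)\ge-\log(6\ell_j)$. Each square passes on less than one unit of mass, and each passage doubles the side length. So Lemma \ref{count} and \eqref{comparable} give
\[
\sum_j\log\ell_j\le\sum_Pn\mu(P)\log\ell_P+\#\mathcal T\cdot\log2\le n\int\log r_n\,d\mu+Cn .
\]
By independence,
\[
\mathbb EF_n=I(n\sigma-n\mu)-\sum_jI(\sigma_j).
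\]
It remains to bound the first term.

Write $n\sigma-n\mu=\sum_PD_P$, where $D_P=n\mu(P)\lambda_P-n\mu|_P$ has total mass zero. We may compute $I(D_P)$ with the kernel $\log\frac{4\ell_P}{|x-y|}$, which is non-negative on $B_P\times B_P$. Dropping the cross term and using \eqref{frostman}, we get
\[
I(D_P)\le Cn\mu(P)(1+e_P).
\]
Let $\chi_P$ be a cutoff that equals $1$ on $B_P$, is supported in $2B_P$, and satisfies $|\nabla\chi_P|\le1/\ell_P$. For $f$ as in \eqref{dual}, let $f_P$ be the mean of $f$ over $2B_P$. By \eqref{dual} and Poincar\'e's inequality,
\[
\Big|\int f\,dD_P\Big|=\Big|\int\chi_P(f-f_P)\,dD_P\Big|\le C\,I(D_P)^{1/2}\|\nabla f\|_{L^2(2B_P)} .
\]
Sum over $P$, and use the Cauchy--Schwarz inequality and the bounded overlap. By \eqref{dual} again, $I(\sum_PD_P)\le C\sum_PI(D_P)$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec:th1}

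In case (H), let $\tau$ be area measure on $K$ and put $\delta=2$. In case (K), let $\tau$ be a $\delta$-regular measure. In both cases $\tau(B_r(z))\le Cr^\delta$ for all $z$ and $r$. Define
\[
Z_n(K)=\int_{K^n}e^{-\frac\beta2\cE}\,d\tau^{\otimes n},\qquad
M_n=-\frac\beta2n^2I_Q(\mu)+n\log n+\Big(\delta-\frac\beta2\Big)n\int\log r_n\,d\mu .
\]

\begin{lemma}\label{free}
We have $\log Z_n(K)\le M_n+Cn$. The reverse inequality $\log Z_n(K)\ge M_n-Cn$ holds in case (K), and in case (H) under \eqref{B}.
\end{lemma}
\begin{proof}
\emph{Upper bound.} Use \eqref{split} and Lemma \ref{onsager} with $\gamma=2\delta/\beta-1$. The integral over $K^n$ then factorizes:
\[
Z_n(K)\le e^{M_n+Cn}\Big(\frac1n\int_Kr_n^{-\delta}e^{-\frac\beta2n\zeta}\,d\tau\Big)^n .
\]
Each cell contributes $O(1)$ to the last integral, so $\cS$ contributes $O(n)$ by Lemma \ref{count}. The region outside $\cS$ occurs only in case (H). There $r_n^{-2}=n$, and $\zeta\ge\frac\epsilon2\log|z|$ for large $|z|$. So this region also contributes $O(n)$.

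\emph{Lower bound.} Put $\vartheta_P=\tau(B_P)/\ell_P^\delta$. We first check that
\begin{align}\label{thick}
\sum_P\mu(P)\log^+\frac1{\vartheta_P}\le C .
\end{align}
In case (K) we have $\vartheta_P\ge c$. In case (H) we have $\vartheta_P\ge\theta(x)$ for every $x\in P\cap K$, so the contribution of $\nu$ is bounded by \eqref{B}. Also $\mu_0(P\cap K)\le C\vartheta_P\ell_P^2$, so the contribution of $\mu_0|_K$ is at most $C\sum_P\ell_P^2\le C$. This proves \eqref{thick}.

Apply Lemma \ref{trial} with $\lambda_P=\tau|_{B_P}/\tau(B_P)$. Since $\lambda_P(B_s(x))\le\min\{1,C(s/\ell_P)^\delta/\vartheta_P\}$, we have $e_P\le C(1+\log^+\frac1{\vartheta_P})$. Each $P$ meets $\supp\mu$, so \eqref{zeta} gives $\zeta\le C/n$ on $B_P$. By \eqref{split} and \eqref{thick},
\begin{align}\label{meanenergy}
\mathbb E\,\cE\le n^2I_Q(\mu)+n\int\log r_n\,d\mu+Cn .
\end{align}

Let $g_j$ and $g$ be the densities of $\sigma_j$ and $\sigma$ with respect to $\tau$. After a uniformly random relabeling, the configuration has density
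\[
p(z_1,\dots,z_n)=\frac1{n!}\sum_{\pi\in S_n}\prod_kg_{\pi(k)}(z_k)\le\frac1{n!}\prod_k\sum_jg_j(z_k)\le e^n\prod_kg(z_k).
\]
Each marginal of $p$ is $\sigma$. Hence $\int p\log p\,d\tau^{\otimes n}\le n+n\int g\log g\,d\tau$.

The function $g$ is a sum of the terms $\mu(P)1_{B_P}/\tau(B_P)$, and only a bounded number of them are nonzero at any point. Using the convexity of $x\log x$, the bound $n\mu(P)\le C$, \eqref{comparable} and \eqref{thick}, we obtain
\[
\int g\log g\,d\tau\le C+\sum_P\mu(P)\log\frac{\mu(P)}{\tau(B_P)}\le C-\log n-\delta\int\log r_n\,d\mu .
\]
Jensen's inequality gives $\log Z_n(K)\ge-\frac\beta2\mathbb E\,\cE-\int p\log p\,d\tau^{\otimes n}$. Together with \eqref{meanenergy}, this proves the lower bound.
\end{proof}

In case (H), we have $\cP_n=Z_n(K)/Z_n(\C)$. The denominator is covered by Lemma \ref{free} with $\Omega=\emptyset$, in which case $\mu=\mu_0$, $r_n=n^{-1/2}$, and \eqref{B} is trivial. For the numerator, the last bound in \eqref{dirichlet} and the bounded density of $\mu_0$ give
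\[
\int\log r_n\,d\mu=-\tfrac12\log n-H_n+O(1).
\]
Subtracting the two expressions for $M_n$ and using \eqref{leading}, we arrive at \eqref{main}. Condition \eqref{B} entered only in the lower bound for $Z_n(K)$. This proves Theorem \ref{th1}.

\section{Proofs of Theorems \ref{th2} and \ref{th3}}\label{sec:th2}

We first move the entropy from the rough wall to the level sets of $u$ at height of order $1/n$. There it can be computed by integration by parts.

Fix $a\in\{\frac12,1,2\}$. Let $\Theta=\Theta_a$ be the continuous function that equals $0$ on $[0,a/n]$, equals $1$ on $[2a/n,\infty)$, and is linear in between. Define
\[
\mathcal B=\Big\{\frac an<u<\frac{2a}n\Big\},\qquad d\nu'=\frac1{4\pi}\Theta'(u)|\nabla u|^2d^2z=\frac n{4\pi a}1_{\mathcal B}|\nabla u|^2d^2z .
\]
The band $\mathcal B$ lies in $\cS$. In case (K), this follows from $G\ge\log\dist(\cdot,K)$.

\begin{lemma}\label{transfer}
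With $\Phi=\log(\sqrt n\,|\nabla u|)$, we have $H_n=\int\Phi\,d\nu'+O(1)$.
\end{lemma}
\begin{proof}
Let $h=\log\frac1{\sqrt n\,r_n}$ and $w=\int_0^u(1-\Theta(s))\,ds$. The function $u-w$ vanishes near $K$, and $\Delta(u-w)=4\pi\nu'-\Theta(u)q$. By \eqref{lap},
\[
\Delta w=4\pi\nu-4\pi\nu'-(1-\Theta(u))q .
\]
The function $w$ is continuous and is constant outside a compact set. So $\Delta w$ has total mass zero, and hence total variation $8\pi\nu(\C)$. Since $0\le w\le2a/n$, we get $\int|\nabla w|^2=-\int w\,\Delta w=O(1/n)$.

By \eqref{dirichlet}, $|\int h\,\Delta w|\le\|\nabla h\|_2\|\nabla w\|_2=O(1)$ and $\int hq\,d^2z=O(1)$. Therefore
\begin{align}\label{moved}
H_n=\int h\,d\nu'+O(1).
\end{align}

Next we show that $X:=nr_n|\nabla u|$ is bounded on $\mathcal B$. Let $z\in\mathcal B$ and $r=r_n(z)$, and let $x\in K$ be a point nearest to $z$, at distance $d$. If $d<r/4$, then $B_{r/2}(x)\subset B_r(z)$, and \eqref{decayu} gives
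\[
a/n\le u(z)\le C(d/r)^\kappa/n .
\]
So $d\ge cr$ in every case. In $B_{cr}(z)$ we have $u\ge0$ and $|\Delta u|\le\Lambda$. The gradient estimate for such functions yields
\[
|\nabla u(z)|\le C\Big(\frac{u(z)}r+r\Big)\le\frac C{nr},
\]
as claimed.

Finally, $\Phi-h=\log X$. By \eqref{dirichlet},
\[
\int|\log X|\,d\nu'=\frac1{4\pi an}\int_{\mathcal B}X^2|\log X|\,\frac{d^2z}{r_n^2}=O(1).
\]
The lemma follows from this and \eqref{moved}.
\end{proof}

By Sard's theorem, almost every $s>0$ is a regular value of $u$. For such $s$, the set $\{u=s\}$ is a finite union of $C^2$ Jordan curves. Let $k=-\operatorname{div}(\nabla u/|\nabla u|)$ be their curvature, and put $\chi(s)=\frac1{2\pi}\int_{\{u=s\}}k\,|dz|$. By the theorem on turning tangents,
\begin{align}\label{euler}
\chi(s)=N_0(s)-N(s),
\end{align}
where $N_0(s)$ is the number of bounded components of $\{u>s\}$. In case (K), $N_0=0$.

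\begin{lemma}\label{identity}
Let $\psi\ge0$ be a compactly supported, piecewise linear, continuous function on $(0,\infty)$. Then
\begin{align}\label{id}
\int\psi'(u)|\nabla u|^2\,\Phi\,d^2z=\int\psi(u)\,q\,(\Phi+1)\,d^2z-2\pi\int_0^\infty\psi(s)\chi(s)\,ds .
\end{align}
\end{lemma}
\begin{proof}
Put $\Phi_\eta=\frac12\log\big(n(|\nabla u|^2+\eta^2)\big)$. The vector field $\psi(u)\Phi_\eta\nabla u$ is Lipschitz and has compact support in $\Omega$, so its divergence integrates to zero.

Where $\nabla u\ne0$, the second derivative of $u$ in the direction of $\nabla u$ equals $\Delta u+k|\nabla u|$. Hence
\[
\nabla u\cdot\nabla\Phi_\eta=\frac{|\nabla u|^2}{|\nabla u|^2+\eta^2}\big(-q+k|\nabla u|\big),\qquad|k|\,|\nabla u|\le|D^2u| .
\]
On $\{\nabla u=0\}$ we have $q=0$ almost everywhere. Let $\eta\to0$, using monotone convergence for $\int\psi(u)q\Phi_\eta$ and dominated convergence for the other terms. The coarea formula turns $\int\psi(u)k|\nabla u|\,d^2z$ into $2\pi\int\psi\chi\,ds$, and \eqref{id} follows.
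\end{proof}

\subsection{Proof of Theorem \ref{th2}}

In case (H), $u$ is bounded, so we may take $\psi=\Theta$ in \eqref{id}. With Lemma \ref{transfer} and \eqref{euler}, this gives
\begin{align}\label{Hn}
H_n=\int_\Omega\Theta(u)\log\big(\sqrt n\,|\nabla u|\big)\,d\mu_0+\frac12\int_0^\infty\Theta(s)\big(N(s)-N_0(s)\big)\,ds+O(1).
\end{align}
We estimate three error terms.

First, let $s$ be a regular value and let $V$ be a component of $\{u>s\}$. Then $\int_{\partial V}|\nabla u|=\int_Vq\le\Lambda|V|$. The isoperimetric and Cauchy--Schwarz inequalities give
\[
4\pi|V|\le\int_{\partial V}|\nabla u|\,\int_{\partial V}|\nabla u|^{-1},
\]
so $\int_{\partial V}|\nabla u|^{-1}\ge4\pi/\Lambda$. By the coarea formula, $\int_0^\infty N_0\,ds\le\Lambda|\Omega|/(4\pi)$.

Second, $q\ge c$ in $\Omega$, so comparison with inscribed disks gives $u\ge cd^2$. Thus $d\le Cn^{-1/2}$ wherever $\Theta(u)<1$, and
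\[
\log n\int_\Omega(1-\Theta(u))\,d\mu_0=O(L_n).
\]

Third, we claim that
\begin{align}\label{loggrad}
\int_\Omega\Theta(u)\,\big|\log|\nabla u|\big|\,d^2z=O(L_n).
\end{align}
The positive part of the logarithm contributes at most $\int|\nabla u|^2=\int uq<\infty$.

For the negative part, let $R$ be a Whitney square of $\Omega$ with side $\ell$. Since $u+Q$ is bounded and harmonic in $\Omega$, we have $|D^2u|\le C\ell^{-2}$ and $|D^3u|\le C\ell^{-3}$ on $R$. For $t>0$, let $T(p)=\max\{-t,\min\{p,t\}\}$. Integrating by parts in $x$, we find
\[
\int_{R\cap\{|u_x|<t\}}u_{xx}^2\,d^2z=\int_Ru_{xx}\,\partial_x\big(T(u_x)\big)\,d^2z\le\frac{Ct}\ell .
\]
The same bound holds with $y$ in place of $x$. As $u_{xx}^2+u_{yy}^2\ge q^2/2\ge c$, it follows that $|R\cap\{|\nabla u|<t\}|\le Ct\ell^{-3}|R|$. Integration against $dt/t$ over $(0,1)$ gives
\[
\int_R\log^+\frac1{|\nabla u|}\,d^2z\le C|R|\log(2+1/\ell).
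\]
By \eqref{decayu} we have $u\le Cd^\kappa$. So only squares with $\ell\ge cn^{-1/\kappa}$ meet the support of $\Theta(u)$. Summing over these squares proves \eqref{loggrad}.

Inserting the three estimates in \eqref{Hn}, we obtain
\[
H_n=\tfrac12\mu_0(\Omega)\log n+\frac12\int_0^\infty\Theta_a(s)N(s)\,ds+O(L_n).
\]
This holds for both $a=1$ and $a=\frac12$, and $\Theta_1\le1_{(1/n,\infty)}\le\Theta_{1/2}$. Theorem \ref{th2} follows.

\begin{proof}[Proof of Corollary \ref{cor}]
The function $u$ is superharmonic in $\Omega$. By the minimum principle, each bounded component of $\{u\le s\}$ meets $K$, and so contains a bounded component of $K$. Hence $N(s)$ is at most the number of bounded components of $K$. Also $N(s)=0$ for $s\ge\max u$. This proves $(i)$. Assertion $(ii)$ is immediate, and $(iii)$ follows from Lemma \ref{example}.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}

In case (K), translate so that $0\in K$, and let $s_1=2\log(5\diam K)$. Recall that $u=-2U^\nu$. If $u(z)\ge s_1$, then $|z|\ge4\diam K$, and $|\nabla u(z)|$ is comparable to $1/|z|$.

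Apply \eqref{id} with $q=0$ and with the function $\psi$ that equals $\Theta$ on $(0,s_1]$ and then decreases linearly to $0$ on $[s_1,s_1+1]$. The flux of $\nabla u$ through each level set is $4\pi$. So the region $\{s_1<u<s_1+1\}$ contributes $-2\pi\log n+O(1)$ to the left-hand side of \eqref{id}. By Lemma \ref{transfer} and \eqref{euler},
\[
H_n=\tfrac12\log n+\frac12\int_0^\infty\Theta_a(s)\big(N(s)-1\big)\,ds+O(1).
\]
By the argument principle applied to $\partial G$, the number $N(s)-1$ counts the critical points with $2G>s$. Hence $W_n(K)=\frac12\int_{2/n}^\infty(N-1)\,ds$. Taking $a=2$ and $a=1$, we conclude that
\begin{align}\label{entropyK}
-\int\log r_n\,d\nu=\tfrac12\log n+H_n=\log n+W_n(K)+O(1).
\end{align}
Since $I(\nu)=0$, formula \eqref{fractal} follows from \eqref{entropyK} and Lemma \ref{free}.

For \eqref{fekete}, note that $\log V_n(K)=-\min_{K^n}F_n$ by \eqref{split}. Lemma \ref{onsager} with $\gamma=-1$ gives $\min F_n\ge n\int\log r_n\,d\nu-Cn$. For the reverse inequality, apply Lemma \ref{trial} with $\lambda_P=\nu|_P/\nu(P)$. By \eqref{frostman} we have $\nu(P)e_P\le C/n$, so $\sum_P\nu(P)e_P\le C$ by Lemma \ref{count}. Hence $\min F_n\le n\int\log r_n\,d\nu+Cn$. With \eqref{entropyK}, this completes the proof of Theorem \ref{th3}.

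\section{Application}\label{sec:app}

We record what Theorem \ref{th3} says about two classical extremal problems. Let $K$ be a compact set of capacity one. Let $t_k$ be the least supremum norm on $K$ of a monic polynomial of degree $k$; these numbers are the Widom factors of $K$. Recall that $K$ satisfies the \emph{Parreau--Widom condition} if $\sum_{\nabla G(w)=0}G(w)<\infty$.

\begin{corollary}\label{corapp}
\begin{enumerate}[$(i)$]
\item There is an absolute constant $C$ such that $V_n(K)\le(Cn)^n$ for every continuum $K$ of capacity one and every $n\ge2$.
\item Under \eqref{A}, the sequence $V_n(K)^{1/n}/n$ is bounded if and only if $K$ satisfies the Parreau--Widom condition.
\item Under \eqref{A}, we have $\frac2n\sum_{k<n}\log t_k\ge W_n(K)-C$. In particular, bounded Widom factors force the Parreau--Widom condition. If $K$ also supports a $\delta$-regular measure with $\delta<1$, then $\max_{k<n}t_k\ge cn^{(1/\delta-1)/2}$.
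\end{enumerate}
\end{corollary}
\begin{proof}
A continuum of capacity one has $1\le\diam K\le4$ and satisfies \eqref{A} with $c_0=1/8$. Its Green function has no critical points. So $(i)$ follows from \eqref{fekete}; for small $n$ use $V_n(K)\le4^{n(n-1)}$. Assertion $(ii)$ also follows from \eqref{fekete}, since $W_n(K)$ increases to $\sum G(w)$.

For $(iii)$, write the Vandermonde determinant in the basis of extremal monic polynomials. Hadamard's inequality gives $V_n(K)\le n^n\prod_{k<n}t_k^2$, which proves the first claim. In the $\delta$-regular case,
\[
\int r_n^\delta\,d\nu\le C\sum_P\nu(P)\ell_P^\delta\le\frac Cn\sum_P\tau(B_P)\le\frac Cn .
\]
Jensen's inequality and \eqref{entropyK} then give $W_n(K)\ge(\frac1\delta-1)\log n-C$.
\end{proof}

For the middle-third Cantor set, $\delta=\log2/\log3$. Thus its Widom factors satisfy $\max_{k<n}t_k\ge cn^{0.29}$. For subsets of $\R$, the implication from bounded Widom factors to the Parreau--Widom condition was obtained in \cite{CSYZ} under a rational independence assumption on harmonic measures.

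\appendix

\section{A hole with a non-universal coefficient}

We construct the hole of Corollary \ref{cor}$(iii)$. The idea is to surround each island by infinitely many rings of smaller islands. The large islands then provide thickness but receive no charge.

Let $D$ be a closed disk with center $z_D$ and radius $\ell_D$, and write $\lambda D$ for its concentric dilate. For $k\ge1$, the \emph{children of level $k$} of $D$ are the closed disks of radius $2^{-k}\ell_D/100$ centered at
\[
z_D+(1+2^{-k})\,\ell_D\,e^{2\pi ij/2^k},\qquad1\le j\le2^k .
\]
Let $\Omega_0\subset S$ be an open disk with $\Delta Q>0$ on $\bar\Omega_0$. Start from a disk $D_0$ with $\ell_{D_0}\le1$ and $20D_0\subset\Omega_0$, and take children repeatedly. Let $E$ be the closure of the union of all these disks, and put $\Omega=\Omega_0\setminus E$.

For each disk $D$ of the family, all its descendants lie in $2D$, and $10D\setminus2D\subset\Omega$. A point of $E\cap2D$ lies either in $D$ or in $2D'$ for exactly one child $D'$.

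\begin{lemma}\label{example}
This hole satisfies \eqref{A} and \eqref{B}, and $W_n\ge c\log n$ for all large $n$.
\end{lemma}
\begin{proof}
\emph{Thickness.} Let $x\in E$ and $r\le\ell_{D_0}$. Let $D$ be the smallest disk of the family with $x\in2D$ and $\ell_D>r/4$. If $x\in D$, then $|D\cap B_r(x)|\ge cr^2$.

Otherwise $x\in2D'$ for a child $D'$ with $\ell_{D'}\le r/4$, and so $D'\subset B_r(x)$. If $\ell_{D'}\ge r/400$, then $|D'|\ge cr^2$. If not, then $\dist(x,D)\le102\,\ell_{D'}<r/2$, and again $|D\cap B_r(x)|\ge cr^2$. Hence $\theta\ge c$ on $K$, which gives \eqref{A} and \eqref{B}.

\emph{Distribution of the charge.} Put $m_D=\nu(2D)$ and $D^{(k)}=(1+2^{-k})D$. We regard $\nu$ as the exit distribution of Brownian paths with initial distribution $\mu_0|_\Omega$. A path at a point of $3D\cap\Omega$ exits $\Omega$ in $2D$ with probability at least $c$. Hence $m_D\ge c\ell_D^2$, and the paths that ever reach $D^{(1)}$ have total mass at most $Cm_D$.

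A path on $\partial D^{(k)}$ hits $K$ before reaching $D^{(k+1)}$ with probability at least $c$, because there is a child of level $k$ within distance $C2^{-k}\ell_D$. The paths that start in $D^{(j)}\setminus D^{(j+1)}$ have mass at most $C2^{-j}\ell_D^2$. The strong Markov property therefore gives, for some $\rho<1$,
\begin{align}\label{tails}
\nu(D^{(k)})\le C\rho^k\,m_D .
\end{align}
In particular, $\nu(D)=0$ for every $D$.

A random point $x$ with law $\nu|_E/\nu(E)$ thus determines an infinite line of descendants $D_0,D_1,\dots$ with $x\in2D_g$. By \eqref{tails}, the level of $D_{g+1}$ has bounded conditional expectation given $D_g$. Hence $\mathbb E\log(1/\ell_{D_g})\le Cg$ for $g\ge1$. By Markov's inequality and the bound $m_D\ge c\ell_D^2$, the disks of generation $g$ with $m_D\ge e^{-Cg}$ have $\sum m_D\ge\nu(E)/2$.

\emph{Counting islands.} By \eqref{lap}, the mean of $u$ over $\partial(5D)$ exceeds its mean over $\partial(2D)$ by $2m_D\log\frac52+O(\ell_D^2)$. Moreover $u\ge c\ell_D^2$ on $\partial(5D)$. Harnack's inequality in $10D\setminus2D$ then gives $u\ge c_1m_D$ on $\partial(5D)$, for some $c_1>0$.

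These circles show that the disks with $c_1m_D>s$ lie in distinct bounded components of $\{u\le s\}$. Consequently,
\[
W_n\ge\frac12\sum_D\Big(c_1m_D-\frac1n\Big)_+ .
\]
For a small enough $c$, each generation $1\le g\le c\log n$ contributes at least $c_1\nu(E)/8$ to the right-hand side. This proves the lemma.
\end{proof}

\end{document}
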